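# Analytic free boundaries branch only in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the branch set of the two-phase Bernoulli problem with analytic data has Hausdorff dimension at most $d-2$ in every dimension $d$, and is locally finite if $d=2$. The same holds for the multiphase optimization problem for the first Dirichlet eigenvalue, whose planar optimal cells are therefore bounded by finitely many analytic arcs. We also obtain a higher-dimensional form of Sakai's theorem: the free boundary in the classical obstacle problem with analytic data is an analytic hypersurface outside a closed set of dimension at most $d-2$. The main step is a strong unique continuation argument that uses neither a frequency function nor a center manifold.

## 1. Introduction

Spolaor, Trey and Velichkov [STV] proved $C^{1,\alpha}$ regularity in the plane for the solutions of
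$$\min\Big\{\sum_{i=1}^k\big(\lambda_1(\Omega_i)+Q_i|\Omega_i|\big):\ \Omega_1,\dots,\Omega_k\subset D\text{ open and disjoint}\Big\},\qquad Q_i>0.\tag{1.1}$$
De Philippis, Spolaor and Velichkov [DSV1] proved $C^{1,\alpha}$ regularity near contact points in every dimension, both for (1.1) and for minimizers of the two-phase Bernoulli functional. These theorems do not say how two touching boundaries separate. Two $C^{1,\alpha}$ graphs can branch along a Cantor set of positive measure. The best previous results on this question are the following.

* **In the plane**, Ferreri, Spolaor and Velichkov [FSV2] proved that two-phase branch points are locally finite for harmonic phases and constant weights, extending [DSV2]. They left analytic weights open and gave counterexamples for smooth weights.
* **In higher dimensions**, the same authors [FSV1] proved the bound $d-2$ for one phase touching an analytic wall. For two phases they had to assume that an analytic hypersurface separates them.
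* **For the obstacle problem**, Sakai [Sa] gave a complete description in the plane. In higher dimensions, after [Ca, FiS, FRS], Franceschini and Zatoń [FZ] showed that the singular set is locally *contained in* a smooth hypersurface, up to dimension $d-2$. This does not bound the branch set, whose dimension is listed as open in [FSV1].

We prove the sharp dimension bound for all three problems.

Let $\Omega_1,\Omega_2$ be disjoint open subsets of an open set $D\subset\mathbb R^d$, $d\ge2$, each locally a $C^{1,2\alpha}$ epigraph, where $0<\alpha<1/2$. Boundaries are taken in $D$. Let $u_i$ be $C^{1,2\alpha}$ up to $\partial\Omega_i$, and let $f_i$ and $Q_i>0$ be real analytic functions. Put $\mathcal C=\partial\Omega_1\cap\partial\Omega_2$ and $p_i=|\nabla u_i|^2-Q_i$. The two-phase problem is
$$\begin{cases}u_i>0,\quad-\Delta u_i=f_i(x,u_i)&\text{in }\Omega_i,\\ u_i=0&\text{on }\partial\Omega_i,\\ p_i=0&\text{on }\partial\Omega_i\setminus\mathcal C,\\ p_1=p_2\ge0&\text{on }\mathcal C.\end{cases}\tag{1.2}$$
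Let $S=\mathcal C\cap\{p_1=0\}$. Let $\mathcal B$ be the closed set obtained from $S$ by removing the points near which $\partial\Omega_1=\partial\Omega_2=S$. It contains every *branch point*, that is, every point of $\mathcal C$ that is a limit of one-phase boundary points.

**Theorem A.** *We have $\dim_{\mathcal H}\mathcal B\le d-2$, and $\mathcal B$ is locally finite if $d=2$. Each $\partial\Omega_i\setminus\mathcal B$ is an analytic hypersurface.*

By [DSV1], this applies near every two-phase point of a local minimizer of $\int|\nabla u|^2+Q_1|\{u>0\}|+Q_2|\{u<0\}|$, for arbitrary constants $Q_i>0$.

**Theorem B.** *Let $D$ be a bounded domain with analytic boundary, and let $k\ge2$. Let $(\Omega_i)$ solve (1.1), each $\Omega_i$ being the positivity set of its first eigenfunction. Then $\partial\Omega_i$ is analytic outside a closed set $\mathcal B_i$ of dimension at most $d-2$, which is finite if $d=2$. Each component of $\partial\Omega_i\setminus\mathcal B_i$ lies in $\partial D$, or lies in a single $\partial\Omega_j$ with $j\ne i$, or meets none of these sets.*

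**Theorem C.** *Let $u\ge0$ solve $\Delta u=f\,1_{\{u>0\}}$ in $D\subset\mathbb R^d$, $d\ge3$, with $f>0$ analytic. Let $\Sigma$ be its singular set, and let $\Sigma^{\rm an}\subset\Sigma$ be the set of points near which $\{u=0\}$ is an analytic hypersurface. Then $\Sigma^{\rm an}$ is closed in $D$, and*
$$\dim_{\mathcal H}(\Sigma\setminus\Sigma^{\rm an})\le d-2 .$$
*In particular, the branch set $\Sigma\cap\overline{\operatorname{int}\{u=0\}}$ has dimension at most $d-2$, and the free boundary is analytic outside a closed set of dimension at most $d-2$. If $D$ is convex and $\{u=0\}$ is compact, then $\dim_{\mathcal H}\Sigma\le d-2$.*

Cylinders over the planar examples in [DSV2, DEST, Sa] show that the bounds in Theorems A and C are sharp. Both theorems fail for $C^\infty$ data [FSV2, Sc]. We do not address rectifiability or finiteness of $\mathcal H^{d-2}$.

**Method.** Let $g\ge0$ be the gap between the boundaries and $p\ge0$ the contact pressure. The difficulty is to show that if both vanish to infinite order at a point, then they vanish near it.

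We remove the pressure from a ball, which makes the solution analytic there, and put it back one shell at a time. Along the way we follow a finite-part integral of $g$ against a weight comparable to $|x|^{-\lambda}$, with $\lambda\in2\mathbb N+\frac12$. Each shell *decreases* this integral, but its final value is nonnegative. This bounds a negative moment of $p$ and lets us double $\lambda$ with a summable loss of radius.

Combining a sign condition with analyticity goes back to the local Hopf lemma of Baouendi and Rothschild [BR], extended to linear analytic equations by Berhanu [Be]. For the Laplacian and a pure power weight, the sign we use is the one behind the frequency gap of Franceschini and Savin [FS]. We also borrow complex scaling (Aguilar–Balslev–Combes), the parameter trick for analyticity (Angenent), and the contours of singularity analysis (Flajolet–Odlyzko).

**Notation.** From now on $d=n+1\ge3$; planar problems are treated by adding a dummy variable. We write $\mathbb H=\{x_d\ge0\}$, $\mathbb R^n=\partial\mathbb H$, $B_r^+=B_r\cap\mathbb H$ and $B_r'=B_r\cap\mathbb R^n$. The kernel $\Gamma=c_d|x|^{2-d}$ is normalized by $-\Delta\Gamma=2\delta_0$. For complex vectors, $z\cdot z=\sum z_j^2$ and $|z|$ is the Hermitian norm. The symbol $O(r^\infty)$ means $O(r^k)$ for every $k$.

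## 2. A linear functional with a sign

### 2.1. Definition

Set
$$\phi(s)=-\log s+\tfrac12(s^2-1),\qquad\Phi(\ell)=\phi(e^{-\ell}).$$
Since $\Phi(0)=0$ and $\Phi'=1-e^{-2\ell}$ is increasing and concave, for $\ell,\ell'\ge0$ and $0\le a\le1$ we have
$$\begin{gathered}\Phi(\ell+\ell')\ge\Phi(\ell)+\Phi(\ell'),\qquad a^2\Phi(\ell)\le\Phi(a\ell)\le a\Phi(\ell),\\ \tfrac12\min(\ell,\ell^2)\le\Phi(\ell)\le\min(\ell,\ell^2).\end{gathered}\tag{2.1}$$
For $0<t<1$, $|a|\le\frac1{10}$ and $0\le\beta\le\frac\pi2$, the inequality $\sin\beta\ge2\beta/\pi$ gives
$$\begin{aligned}\operatorname{Re}\phi(te^{(i+a)\beta})-\phi(t)&=-a\beta+\tfrac{t^2}2(e^{2a\beta}-1)-t^2e^{2a\beta}\sin^2\beta\\&\le-a\beta(1-t^2)-\tfrac14t^2\beta^2.\end{aligned}\tag{2.2}$$
If $a=-\varepsilon$, the right side is at most $\min\{\pi\varepsilon/2,\ \varepsilon^2(1-t^2)^2/t^2\}\le7\varepsilon\phi(t)$, because $\phi(t)\ge(1-t)^2$.

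Let
$$\mathcal D_\eta=\bigcup_{-1<c<1}\{s\in\mathbb C:|s-c|<(1-\eta)(1-|c|)\}.$$
This is the interior of the convex hull of $\pm1$ and the disc of radius $1-\eta$. Given a small $\varepsilon>0$, fix $\eta\in(0,\frac14)$ so that $\mathcal D_\eta$ contains the spiral $e^{(i-\varepsilon)\beta}$, $0<\beta\le\pi/2$.

Let $\lambda=2N+\frac12$, where $N$ is a large integer, and put $\mu=e^{\lambda\phi}$. For a real function $v$ on $B_1'$, let $\bar v(s)$ be the mean of $v(s\omega)$ over $\omega\in S^{n-1}$. If $\bar v$ is integrable and is analytic near $0$, define
$$\mathcal M[v]=\int_{s_1}^1\bar v\,\mu\,\frac{ds}s-(\operatorname{Re}+\operatorname{Im})\int_\gamma\bar v\,\mu\,\frac{ds}s .$$
Here $\gamma$ runs in the first quadrant from $s_1\in(0,1)$ to the positive imaginary axis, and $\bar v$ must be holomorphic on the region enclosed by $\gamma$ and the axes.

The value does not depend on $s_1$ or $\gamma$. Indeed, $\bar v$ is even, so on the imaginary axis the integrand lies in $e^{-i\pi/4}\mathbb R$, where $\operatorname{Re}+\operatorname{Im}$ vanishes. Taking $\gamma$ to be the spiral starting at $T$ gives
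$$|\mathcal M[v]|\le C\,\|v\|_T\ \mu(T)^{1+7\varepsilon},\qquad\|v\|_T:=\sup_{T\mathcal D_\eta}|\bar v|+\int_T^1|\bar v|\frac{ds}s.\tag{2.3}$$

### 2.2. The sign on Green functions

Let $x\in\mathbb R^n$, $t=|x|\in(0,1)$ and $\rho=(\sqrt t-t)/2$. A real function $G=\Gamma(\cdot-x)+E$ on $B_1'\setminus\{x\}$ is *admissible* if it satisfies the four conditions below. The small constants $c_0,\delta_*$ depend only on $d$ and are fixed in the next proof.

* **(K1)** $|E(y)|\le\delta_*|y-x|^{1-n}$.
* **(K2)** For real $y\neq x$ with $|y|\le t+\rho$, the function $E$ extends holomorphically to the complex ball of radius $\frac14\min(|y-x|,\rho)$ about $y$, with bound $\delta_*|y-x|^{1-n}$.
* **(K3)** The function $E(x+z)$ continues holomorphically, with bound $\delta_*|z|^{1-n}$, from real $z$ and $\vartheta=0$ to the Riemann domain
$$\{(z,\vartheta)\in\mathbb C^n\times(-2\pi,2\pi):\ |z|<\rho/8,\ \ e^{-2i\vartheta}z\cdot z\in(c_0|z|^2,\infty)\}.$$
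* **(K4)** For each $\omega\in S^{n-1}$, the function $G(s\omega)$ extends holomorphically to $s\in t\mathcal D_\eta$, with bound $C_\eta\operatorname{dist}(s,\{\pm t\})^{1-n}$.

**Lemma 2.1.** *There are $\varepsilon_*,c_*>0$, depending only on $d$, with the following property. If $\varepsilon\le\varepsilon_*$ and $\lambda$ is large depending on $d,\eta,C_\eta$, then every admissible $G$ with $t\le1-\lambda^{-1/4}$ satisfies*
$$\mathcal M[G]\le-c_*\,\mu(t)/\lambda .$$

*Proof.* Put $h=1-t$ and $\Lambda=\lambda(1-t^2)$. Then $\lambda^{3/4}\le\Lambda\le\lambda$, $\Lambda h\ge\sqrt\lambda$ and $h^{-2}\le\Lambda$. Write
$$K(\sigma)=t^{n-1}\bar G(te^\sigma)=K_0(\sigma)+K_1(\sigma),$$
where $K_0$ comes from $\Gamma$ and $K_1$ from $E$.

*Step 1: continuation beyond $|s|=t$.* We will choose small dimensional constants $t_0,c_1,c_2$, in this order. If $t\le t_0$, let $\theta_0=\pi$ and $\beta_0=\pi/2$. Otherwise let $\theta_0=c_1h$ and $\beta_0=c_2\theta_0$. In both cases $ch\le\beta_0\le\theta_0/2$. Set
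$$\mathcal T=\{\sigma\ne0:\ 0\le\operatorname{Im}\sigma\le\beta_0,\ \ -\beta_0\le\operatorname{Re}\sigma\le\tfrac1{10}\operatorname{Im}\sigma\}.$$
Let $e=x/t$. For real $\sigma$,
$$K_1(\sigma)=c_nt^{n-1}\int_{S^{n-1}\cap e^\perp}\int_0^\pi E(x+z)\sin^{n-2}\theta\,d\theta\,d\omega',$$
where $z=te^\sigma(e\cos\theta+\omega'\sin\theta)-x$. Note that
$$z\cdot z=4t^2e^\sigma\sinh\frac{\sigma+i\theta}2\,\sinh\frac{\sigma-i\theta}2 .$$

Replace the segment $[0,\theta_0]$ by the path $\theta=\tau-i\tau(1-\tau/\theta_0)$, $0\le\tau\le\theta_0$. For $\sigma\in\mathcal T$ we have $|\sigma\pm i\theta|\ge c(|\sigma|+\tau)$, for the following reasons.

* The angle between $\sigma$ and $i\theta$ is at most $3\pi/4$.
* If $\tau\le3\theta_0/4$, then $\operatorname{Re}(i\theta)\ge\frac14\operatorname{Im}(i\theta)$, so this angle is also bounded below.
* If $\tau\ge3\theta_0/4$, the imaginary parts differ by at least $\theta_0/4$.

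Since $|\operatorname{Im}(\sigma\pm i\theta)|\le3\pi/2$, it follows that
$$|z\cdot z|\ge ct^2(|\sigma|+\tau)^2,\qquad|z|\le Ct(|\sigma|+\tau).$$
Fix $c_0$ so that $|z\cdot z|\ge2c_0|z|^2$, and fix $t_0,c_1$ so that $|z|<\rho/16$. Neither hyperbolic sine takes a positive real value, so the continuous argument of $z\cdot z$ has modulus at most $5\pi/2$. Thus (K3) applies along the path. For real $\sigma<0$ the same bounds hold during the linear homotopy from the segment to the path, so the integral is unchanged.

The part $\theta\in[\theta_0,\pi]$, if present, continues to $\mathcal T$ by (K2) when $c_2$ is small. Hence $K_1$ is holomorphic near $\mathcal T$. Cauchy estimates give
$$|K_1'(\sigma)|\le C\delta_*\Big(\int_0^{\theta_0}\frac{\tau^{n-2}d\tau}{(|\sigma|+\tau)^n}+\frac1h\int_{\theta_0}^\pi\frac{d\theta}\theta\Big)\le C\delta_*(|\sigma|^{-1}+\Lambda).\tag{2.4}$$

*Step 2: the singularity at $s=t$.* By (K2),
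$$|\nabla E(y)|\le C\delta_*|y-x|^{1-n}(|y-x|^{-1}+\rho^{-1})\quad\text{for }|y|\le t+\rho .$$
So the final bound in (2.4) also holds for real $0<\sigma<ch$. Moreover, $|K_1(1/\Lambda)-K_1(-1/\Lambda)|\le C\delta_*$: use (K1) where $\theta<1/\Lambda$ and the gradient bound elsewhere. By (K1), $|K_1|\le C\delta_*\log\lambda$ at $-1/\Lambda$ and for $\sigma\ge ch$. With $R(r)=1+r+|\log r|$, we obtain
$$|K_1(\sigma)-K_1(-1/\Lambda)|\le C\delta_*R(\Lambda|\sigma|)\quad\text{on }\mathcal T\cup(0,\log\tfrac1t).$$

For $\sigma<0$ we have the classical formula $K_0(\sigma)=c_d\,{}_2F_1(\frac{n-1}2,\frac12;\frac n2;e^{2\sigma})$. For $\sigma>0$ we have $K_0(\sigma)=e^{(1-n)\sigma}K_0(-\sigma)$. This hypergeometric function is holomorphic off $[1,\infty)$, and Gauss's expansion at $1$ gives
$$K_0=-c_*\log(-\sigma)+c'+O(|\sigma|^{1/2})\quad\text{on }\mathcal T,\qquad c_*>0 .$$
Consequently there is a real $b=O(\log\lambda)$ such that, up to an error $O\big((\delta_*+\Lambda^{-1/2})R(\Lambda|\sigma|)\big)$,
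$$K(\sigma)=\begin{cases}b-c_*\log(\Lambda\sigma),&0<\sigma<\log\frac1t,\\ b-c_*\log(\Lambda\sigma)+i\pi c_*,&\sigma\in\mathcal T,\end{cases}\tag{2.5}$$
where $0\le\arg\sigma\le\pi$.

*Step 3: the contour.* The singularity is logarithmic, so we may start $\gamma$ at $s=t$. First follow $\sigma=(i+\frac1{10})\beta$ for $0\le\beta\le\beta_0$. If $t\le t_0$, this reaches the imaginary $s$-axis. Otherwise move horizontally to $(i-\varepsilon)\beta_0$, and then follow $(i-\varepsilon)\beta$ up to $\beta=\pi/2$. Step 1 and (K4) justify this contour.

Let $W(\sigma)=\mu(te^\sigma)/\mu(t)$. On the last two pieces, (2.2) gives $|W|\le e^{-c\lambda h^2}\le e^{-c\sqrt\lambda}$ if $\varepsilon_*$ is small. Also $|K|\le C_\eta\lambda^C$ there. These pieces contribute $o(1/\Lambda)$.

On the first piece, $|W|\le e^{-c\Lambda|\sigma|}$ by (2.2). The same holds on $(0,\log\frac1t)$, by convexity of $\Phi$ and $\Phi(\ell)\ge\ell\Phi'(\ell)/2$. On both rays $\log W=-\Lambda\sigma+O(\lambda|\sigma|^2)$. Since $\lambda/\Lambda^2\le\lambda^{-1/2}$, we may replace $W$ by $e^{-\Lambda\sigma}$ and extend the integrals of the main terms in (2.5) to infinity, at a cost $o(1/\Lambda)$.

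By Cauchy's theorem, $(b-c_*\log\Lambda\sigma)e^{-\Lambda\sigma}$ has the same real integral over both rays. These integrals cancel in $\mathcal M$, leaving
$$\mathcal M[G]=\frac{t^{1-n}\mu(t)}\Lambda\big(-\pi c_*+O(\delta_*)+o(1)\big).$$
Now fix $\delta_*$ small. ∎

### 2.3. Doubling the order of vanishing

Put $\alpha_1=\alpha/(n+2\alpha)<1/d$. Fix $\varepsilon=\min(\varepsilon_*,\alpha_1/2000)$, and with it $\eta$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[1+\varepsilon,\infty)$. Define
$$\chi_\ell(x)=\chi\Big(\frac1\ell\log\frac1{|x|}\Big),\quad T_\ell=e^{-(1+2\varepsilon)\ell},\quad\ell_0=2N^{-1/4},\quad m_\ell=e^{-\alpha_1N\Phi(\ell)/10}.$$
Then $\partial_\ell\chi_\ell\le0$. For $\ell\ge\ell_0$, on the support of $\partial_\ell\chi_\ell$ the radius $t=|x|$ satisfies
$$e^{-(1+\varepsilon)\ell}\le t\le e^{-\ell}\le1-\lambda^{-1/4},\qquad\sqrt t\le T_{\ell/3}.\tag{2.6}$$

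Call a factor *tame* if it is at most $CN^Ce^{C\ell}$, with $C$ independent of $N$ and $\ell$. Examples are $(t-T_\ell)^{-1}$ and $(\sqrt t-t)^{-1}$. By (2.1), a tame factor is at most $e^{o(1)N\Phi(\ell)}$ as $N\to\infty$, uniformly for $\ell\ge\ell_0/3$. Also $\mu(T_\ell)^{1+7\varepsilon}\le e^{(1+12\varepsilon)\lambda\Phi(\ell)}$. Therefore (2.3) gives, uniformly for $\ell\ge\ell_0$ and $t\le e^{-\ell}$,
$$\|v\|_{T_\ell}\le(\text{tame})\cdot m_\ell^{1/2}\quad\Longrightarrow\quad\mathcal M[v]=o\big(\mu(t)/\lambda\big).\tag{2.7}$$

For a measure $\nu\ge0$ on $\mathbb R^n$, let $H(N,R)$ be the statement
$$\nu(B'_{Re^{-\ell}})\le e^{-\sqrt N-N\Phi(\ell)}\quad\text{for all }\ell\ge0.$$

**Lemma 2.2.** *Let $\nu(B_1')\le1$, and let $g\ge0$ on $B_1'$ satisfy $g=O(|y|^\infty)$. Suppose that real functions $g_\ell$, $\ell\ge\ell_0$, satisfy:*

* **(D1)** *$|g_\ell|\le1$ on $B_1'$, and $\bar g_\ell$ is holomorphic and bounded by $1$ on $T_\ell\mathcal D_\eta$.*
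* **(D2)** *$\sup_{B_1'}|g_\ell-g|=O(T_\ell^\infty)$ as $\ell\to\infty$.*
* **(D3)** *$\mathcal M[g_\ell]$ is locally Lipschitz in $\ell$, and almost everywhere*
$$\frac d{d\ell}\mathcal M[g_\ell]\le-\frac{c_*}{2\lambda}\int|\partial_\ell\chi_\ell|\,\mu(|x|)\,d\nu .$$

*If $N$ is large, then $H(2N,e^{-5N^{-1/4}})$ holds.*

*Proof.* First keep $N$ fixed and let $\ell\to\infty$. By (D2), $\bar g_\ell=O(T_\ell^\infty)$ on $(-T_\ell,T_\ell)$. By (D1) and the two-constants theorem, the same holds for complex $|s|\le T_\ell/4$. Take $\gamma$ to be the quarter circle of this radius. Then $g\ge0$ and (D2) give $\liminf\mathcal M[g_\ell]\ge0$.

By (2.3), $\mathcal M[g_{\ell_0}]\le Ce^{17\sqrt N}$. Integrate (D3), and note that $\mu\le e^{17\sqrt N}$ on $B_1'\cap\{\chi_{\ell_0}<1\}$. This yields
$$\int_{B_1'}\mu(|x|)\,d\nu\le e^{20\sqrt N}.$$
The claim follows from Chebyshev's inequality and $\lambda\Phi(\ell+5N^{-1/4})\ge2N\Phi(\ell)+25\sqrt N$. ∎

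**The iteration.** Set $N_k=2^kN_0$, $R_0=1$ and $R_{k+1}=R_k\exp(-5N_k^{-1/4})$. For large $N_0$, every $R_k$ is at least $1/2$.

In both applications $\nu(B_r')=O(r^\infty)$, so $H(N_0,1)$ holds after an initial rescaling. Assuming $H(N_j,R_j)$ for $j\le k$, we will dilate $B_{R_k}$ to $B_1$ and verify (D1)–(D3) with $N=N_k$. The dilation multiplies masses by a harmless factor in $[1,2^d]$. Lemma 2.2 then gives $H(N_{k+1},R_{k+1})$. Letting $k\to\infty$ yields $\nu(B'_{1/2})=0$.

## 3. Unique continuation for thin membranes

Write $Jw=(w,\nabla w)$. We consider the conormal problem
$$\int_{\mathbb H}\nabla w\cdot\nabla\zeta+a(x,Jw)\cdot J\zeta=\int_{\mathbb R^n}p\,\zeta,\tag{3.1}$$
where $a=(a_0,a')$ takes values in $\mathbb C\times\mathbb C^d$. Test functions need not vanish on $\mathbb R^n$.

For compactly supported $F$, let $\mathcal NF$ be the decaying solution of $\int_{\mathbb H}\nabla v\cdot\nabla\zeta=\int_{\mathbb H}F\cdot J\zeta$, given by the reflected Newton kernel. The operator $\mathcal N$ maps $C^\alpha$ to $C^{1,\alpha}$.

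### 3.1. Holomorphic extension with almost no loss of radius

Define the Lie norm and the Lie balls by
$$L(z)=\min_\vartheta\big(|\operatorname{Re}e^{i\vartheta}z|+|\operatorname{Im}e^{i\vartheta}z|\big),\qquad\mathbb L_r=\{L<r\}.$$
We have $|z|\le L(z)\le\sqrt2|z|$, and $L(s\omega)=|s|$ for $s\in\mathbb C$ and real unit vectors $\omega$. Banach's theorem says that a symmetric multilinear form on a real Hilbert space has the same norm as its polynomial. Hence every homogeneous polynomial $P$ of degree $k$ satisfies
$$|P(z)|\le L(z)^k\max_{S^{d-1}}|P|.\tag{3.2}$$

**Lemma 3.1.** *For every $\eta\in(0,1)$ the following holds for small $\delta$. Let $a$ be holomorphic and bounded by $\delta$ on $\mathbb L_1\times\{|\xi|<\frac12\}$. Let $w$ be a complex solution of (3.1) in $B_1^+$ with $p=0$ and $\|w\|_{C^{1,\alpha}}\le\delta$. Then $w$ extends holomorphically to $\mathbb L_{1-\eta}$, where $|Jw|\le C_\eta\delta$.*

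*Proof.* Put $r_1=1-\eta/2$. Choose radial cutoffs $\psi_1,\psi\in C_c^\infty(B_1)$ with $\psi_1=1$ on $B_{r_1}$ and $\psi=1$ near $\operatorname{supp}\psi_1$. Then $v=\psi w$ solves
$$\int\nabla v\cdot\nabla\zeta+\psi\,a(x,Jv)\cdot J\zeta=\int F\cdot J\zeta$$
in $\mathbb H$, where $\|F\|_{C^\alpha}\le C_\eta\delta$ and $F=0$ near $\operatorname{supp}\psi_1$.

For small real $\tau$, pull this equation back by $Y_\tau(y)=e^{\tau\psi_1(y)}y$. The datum $F$ is unchanged. With $r=|y|$ and $b=1+\tau r\psi_1'(r)$, the Dirichlet form becomes
$$\int_{\mathbb H}e^{(d-2)\tau\psi_1}\big(b^{-1}\partial_rv\,\partial_r\zeta+b\,r^{-2}\nabla_\omega v\cdot\nabla_\omega\zeta\big)\,dy.\tag{3.3}$$
Now let $\tau$ range over a thin complex neighborhood of $i[-2\pi,2\pi]$, on which $\operatorname{Re}b\ge\frac12$.

The form (3.3) is invertible on $\dot H^1(\mathbb H)$. After absorbing the exponential into $\zeta$, it is coercive plus compact, hence Fredholm of index zero. Reflect a null solution evenly and expand it in spherical harmonics. Each coefficient is a combination of $(e^{\tau\psi_1}r)^k$ and $(e^{\tau\psi_1}r)^{2-d-k}$. It is regular at $0$ and decays at infinity, so it vanishes. By Schauder estimates, the inverse $\mathcal N_\tau$ maps $C^\alpha$ data supported in $B_1$ to $C^{1,\alpha}$, with norm at most $C_\eta$, and is holomorphic in $\tau$.

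The set $Y_\tau(\operatorname{supp}\psi)$ stays in a compact subset of $\mathbb L_1$. On a small ball of $C^{1,\alpha}$, the pulled-back nonlinear term is therefore holomorphic in $(\tau,v)$ with values in $C^\alpha$. Its size and Lipschitz constant are at most $C_\eta\delta$. The contraction principle gives solutions $v_\tau$, holomorphic in $\tau$, of norm at most $C_\eta\delta$.

By uniqueness, $v_\tau=v\circ Y_\tau$ for small real $\tau$. Hence $\partial_\tau v_\tau=y\cdot\nabla v_\tau$ in $B_{r_1}^+$ for all $\tau$. For a unit vector $\omega\in\mathbb H$, this says that
$$\sigma+i\vartheta\longmapsto v_{i\vartheta}(e^\sigma\omega)$$
is a holomorphic extension of $w(e^\sigma\omega)$ to $\{\sigma<\log r_1,\ |\vartheta|<2\pi\}$.

The real and imaginary parts of $w$ solve a strongly elliptic analytic system with its conormal condition. By difference quotients and Morrey's boundary analyticity theorem [Mo, §6.7], $w=\sum P_k$ near $0$, with $P_k$ homogeneous of degree $k$. The extension above is thus $2\pi i$-periodic for very negative $\sigma$, and hence everywhere. So $w(s\omega)$ is holomorphic and bounded by $C_\eta\delta$ for $|s|<r_1$.

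Cauchy's inequality gives $|P_k|\le C_\eta\delta r_1^{-k}$ on the half-sphere, and by parity on the whole sphere. Now use (3.2). ∎

In particular, a bounded harmonic function in $B_r$ extends to $\mathbb L_{(1-\eta)r}$, with its bound multiplied by $C_\eta$. This classical fact follows directly from (3.2) and the expansion in spherical harmonics.

### 3.2. Membrane systems

A *membrane system* consists of finitely many real functions $w_i\in C^{1,2\alpha}$ near $0\in\mathbb H$, with $Jw_i(0)=0$, and a function $p$ on $\mathbb R^n$. We require the following.

* Each $w_i$ solves (3.1) with datum $\kappa_ip$, where $\kappa_i>0$ and $\sum\kappa_i=1$.
* The nonlinearity $a_i$ is real analytic near $(0,0)$, and $a_i'(x,\xi_0,\xi')=O(|x|+|\xi_0|+|\xi'|^2)$.
* Both $p$ and $g:=\sum w_i|_{\mathbb R^n}$ are nonnegative.

**Theorem 3.2.** *If $p$ and $g$ vanish to infinite order at $0$, then both vanish near $0$.*

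Replace $w_i$ by $r^{-1-\alpha}w_i(r\,\cdot)$, with $r$ small. We may then assume, for any prescribed $\delta>0$, that $a_i$ is holomorphic and bounded by $\delta$ on $\{|x|<10,\ |\xi|<1\}$, and that
$$\|w_i\|_{C^{1,2\alpha}(B_5^+)}+\|p\|_{C^{2\alpha}(B_5')}\le\delta.$$
A further dilation $w_i(R\,\cdot)/R$ with $\frac12\le R\le1$ preserves this with $2\delta$. We choose $\delta$ after $\eta$, then $N_0$, and finally the initial scale $r$.

Drop the index $i$. Fix $\psi\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Let $q$ be a complex function supported in $\overline{B_1'}$, with $\|q\|:=\|q\|_{C^\alpha}\le\delta$. The contraction principle defines $w[q]$ by
$$w[q]=\psi w-\mathcal N\big(\psi\,[a(\cdot,Jw[q])-a(\cdot,J(\psi w))]\big)-\kappa\,\Gamma*q.$$
It is holomorphic in $q$ and has $C^{1,\alpha}$ norm at most $C\delta$. It solves (3.1) in $B_3^+$ with datum $\kappa(p-q)$, and $w[0]=\psi w$.

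Let $A=\psi D_\xi a(\cdot,Jw[q])$, so that $\|A\|_{C^\alpha}\le C\delta$. For $x\in B_1'$, define $G=G[q](x,\cdot)=\Gamma(\cdot-x)+E$ by
$$E=-\mathcal N(AJG).\tag{3.4}$$
To solve this equation, use the norms
$$\|v\|_{X_j}=\sup_{0<r<10}r^{d-1-j}\|v(x+r\,\cdot)\|_{C^{j,\alpha}(B_2^+\setminus B_1^+)},\qquad j=0,1.$$
The estimate $\int|y-z|^{1-d}|z-x|^{1-d}dz\le C|y-x|^{2-d}$ and rescaled Schauder estimates show that $\mathcal N:X_0\to X_1$ is bounded on data supported in $B_4$. So (3.4) has a solution with $\|E\|_{X_1}\le C\delta$.

Differentiating the equation for $w[q]$ gives
$$Dw[q]\,\dot q=-\kappa\int G[q](x,\cdot)\,\dot q(x)\,dx.\tag{3.5}$$
Indeed, both sides solve the same linear fixed-point equation. By the Calderón–Zygmund estimate, its solution is unique in $W^{1,s}(B_4^+)$, for a fixed $1<s<d/(d-1)$.

**Lemma 3.3.** *For small $\delta$ the following hold.*

*(a) For $y\in B_2'$,*
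$$|E(y)|\le C\min\{\delta,\ |x|^\alpha+|y|^\alpha+\|q\|\}\,|x-y|^{1-n}.$$

*(b) Suppose $q=p$ on $B_r'(y)\subset B_2'$. Then $w[q]$ extends holomorphically to $y+\mathbb L_{(1-\eta)r}$, with $|Jw[q]|\le C_\eta\delta$. If also $r\le|x-y|$, then $G$ and $E$ extend there, with bounds $C_\eta|x-y|^{1-n}$ and $C_\eta\delta|x-y|^{1-n}$ respectively. The extensions depend holomorphically on such $q$.*

*(c) If $q$ is real and $q=p$ on $B'_{\sqrt t}$, where $t=|x|>0$, then $G$ is admissible.*

*Proof.* (a) Let $A'$ be the gradient–gradient block of $A$. The assumption on $a'$ gives $|A'(x)|\le C(|x|^\alpha+\|q\|)$. By (3.4),
$$|E(y)|\le C\int_{B_4^+}\frac{|A'(x)|+|z-x|^\alpha+|z-y|^\alpha}{|y-z|^{d-1}|z-x|^{d-1}}\,dz\le C\frac{|A'(x)|+|x-y|^\alpha}{|x-y|^{n-1}}.$$
Combine this with the $X_1$ bound.

(b) Apply Lemma 3.1, with $\eta/2$, to $(w[q](y+r\,\cdot)-w[q](y))/r$. This extends $w[q]$, and hence $A$, with $|A|\le C\delta$. The function $E$ solves (3.1) with zero datum and nonlinearity $A\,(\xi+J\Gamma(\cdot-x))$. Apply the lemma again to $|x-y|^{n-1}E(y+(1-\eta/2)r\,\cdot)$. Holomorphic dependence on $q$ holds at real points. It passes to the uniformly bounded extensions by the theorems of Montel and Morera.

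(c) Parts (a) and (b) give (K1), (K2) and (K4). For (K4), use the centers $y=c\omega$ with radii $t-|c|$.

For (K3), rescale $B_\rho^+(x)$ to $B_1^+$, multiplying $E$ by $\rho^{d-2}$. Then $A$ is holomorphic and $O(\delta)$ on $\mathbb L_1$. Repeat the contraction argument of Lemma 3.1 for $E$, with $r_1=1/2$ and with $X_0,X_1$ in place of $C^\alpha,C^{1,\alpha}$. Three points need checking.

* The source $\Gamma\circ Y_\tau=e^{(2-d)\tau\psi_1}\Gamma$ is holomorphic in $\tau$ with values in $X_1$.
* The map $\mathcal N_\tau:X_0\to X_1$ is bounded. Near $0$, the form (3.3) is $e^{(d-2)\tau}$ times the Dirichlet form. Subtracting a cutoff of $e^{(2-d)\tau}\mathcal NF$ therefore reduces the problem to $C^\alpha$ data.
* Uniqueness persists, because null solutions in $X_1$ are smooth at $0$ by Weyl's lemma.

We obtain $E_\tau$ with $\|E_\tau\|_{X_1}\le C\delta$, equal to $E(e^\tau\cdot)$ on $B_{1/2}^+$ for small real $\tau$. By continuation in $\tau$, the function $\Gamma+e^{(d-2)\tau}E_\tau$ solves, away from $0$, the linear equation with matrix $D_\tau A(e^\tau y)D_\tau$, where $D_\tau=\operatorname{diag}(e^\tau,1,\dots,1)$. This matrix is holomorphic and small. As in (b), $E_{i\vartheta}$ extends to $y+\mathbb L_{(1-c_0/2)|y|}$ for each real $y\in B'_{1/8}\setminus\{0\}$, with bound $C\delta|y|^{1-n}$.

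If $(z,\vartheta)$ is as in (K3), then $e^{-i\vartheta}z=y+iv$ with $|v|<(1-c_0/2)|y|$. Define the continuation to be $E_{i\vartheta}(y+iv)$. The identity $\partial_\tau E_\tau=y\cdot\nabla E_\tau$ shows that $E_{i\vartheta}(e^{-i\vartheta}z)$ is locally independent of $\vartheta$. Thus the continuation is holomorphic in $z$. ∎

*Proof of Theorem 3.2.* We run the iteration of §2.3 with $\nu=p\,dx$. After the dilation, set
$$q_\ell=\chi_\ell\,p,\qquad g_\ell=\sum_iw_i[q_\ell]\big|_{\mathbb R^n}.$$
Apply the interpolation inequality $\|f\|_{C^\alpha}\le C\|f\|_{L^1}^{\alpha_1}\|f\|_{C^{2\alpha}}^{1-\alpha_1}$ to $p(e^{-\ell}\cdot)$ on $B_1'$. The induction hypothesis gives $\|q_\ell\|\le(\text{tame})\,e^{-\alpha_1N\Phi(\ell)}$ for $\ell\ge\ell_0/3$. By (2.1),
$$\|q_\ell\|+\|q_{\ell/3}\|\le m_\ell\le\delta/4\qquad(\ell\ge\ell_0).$$
Lemma 3.3(b) gives (D1). The same interpolation and the infinite-order vanishing of $p$ give (D2).

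By (3.5) and Fubini's theorem,
$$\frac d{d\ell}\mathcal M[g_\ell]=\sum_i\kappa_i\int\mathcal M\big[G_i[q_\ell](x,\cdot)\big]\,|\partial_\ell\chi_\ell(x)|\,p(x)\,dx.$$
Fix $x$ in the support of $\partial_\ell\chi_\ell$. By (2.6), Lemma 3.3(c) and Lemma 2.1,
$$\mathcal M\big[G_i[q_{\ell/3}](x,\cdot)\big]\le-c_*\mu(t)/\lambda.$$
For complex $\tau$ with $|\tau|<\delta/(2m_\ell)$, the function $q_{\ell/3}+\tau(q_\ell-q_{\ell/3})$ has norm at most $\delta$ and equals $p$ on $B'_{T_\ell}$. Apply the Schwarz lemma in $\tau$ to the real and complex bounds of Lemma 3.3. This gives
$$\big\|G_i[q_\ell](x,\cdot)-G_i[q_{\ell/3}](x,\cdot)\big\|_{T_\ell}\le(\text{tame})\,m_\ell .$$
Now (2.7) yields (D3).

Hence $p=0$ near $0$. Then $g$ is analytic near $0$ by Lemma 3.1. It vanishes to infinite order, so it is zero near $0$. ∎

## 4. Proofs of Theorems A and B

### 4.1. Points of finite order

Consider a membrane system that also satisfies $gp=0$. Put $S=\{g=p=0\}$ and
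$$e(y,r)=\frac1{|B_r'|}\int_{B_r'(y)}\Big(p+\frac gr\Big).$$
Note that $r^{n+1}e(y,r)$ is nondecreasing in $r$.

A *Signorini solution* will mean a harmonic function $z$ of polynomial growth in $\mathbb H$ with $z\ge0$, $\partial_dz\le0$ and $z\,\partial_dz=0$ on $\mathbb R^n$. Define $S(z)$ and $e_z$ using the pair $(z,-\partial_dz)$. We use three known facts about nonzero solutions.

* Solutions are $C^{1,1/2}$. Almgren's frequency is nondecreasing, and it is constant only for homogeneous solutions [ACS].
* No homogeneity lies in $(1,\frac32)$ [ACS] or in $(2k,2k+1)$, $k\in\mathbb N$ [FS]. Planar homogeneities lie in $\frac12\mathbb N$.
* $\dim_{\mathcal H}S(z)\le d-2$. For the free boundary see [FoS]. In the interior of the contact set, $S(z)$ is the zero set of the analytic function $\partial_dz$, which is not locally zero.

Polynomial growth bounds the frequency. Compactness and uniqueness for the Cauchy problem then give $t\,e_z(0,t)\asymp\|z(t\,\cdot)\|_{L^2(\partial B_1\cap\mathbb H)}$.

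Call $\beta>0$ a *gap* if $1+\beta$ is not a homogeneity. By monotonicity of the frequency,
$$\beta\text{ is a gap and }e_z(0,t)\le Ct^\beta\text{ for all }t>0\quad\Longrightarrow\quad z=0.\tag{4.1}$$

**Lemma 4.1.** *Let $S\ni y_k\to0$, $r_k\to0$ and $e_k\ge cr_k^M$. Suppose that $e(y_k,tr_k)\le Ce_kt^M$ for $1\le t\le1/r_k$. Then there is a Signorini solution $z$ such that, along a subsequence,*
$$g_k:=\frac{g(y_k+r_k\cdot)}{r_ke_k}\to z\ \text{ in }L^1_{\rm loc}(\mathbb R^n),\qquad p_k:=\frac{p(y_k+r_k\cdot)}{e_k}\rightharpoonup-\partial_dz\ \text{ as measures}.$$

*Proof.* Let $\psi_0$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $q^r=\psi_0(|x-y_k|/r)\,p$. Since $p(y_k)=0$, we have $\|q^r\|\le C\delta r^\alpha$. Integrate (3.5) over $0<r<r_0$, with $r_0$ small and fixed:
$$g=\sum_iw_i[q^{r_0}]+\int\mathcal G(x,\cdot)\,q^{r_0}(x)\,dx .$$
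Here $\mathcal G(x,\cdot)$ is an average of the $G_i[q^r](x,\cdot)$ with $|x-y_k|\le r\le2|x-y_k|$. The first term is bounded and holomorphic on a complex ball of fixed radius about $y_k$.

By Lemma 3.3, the rescaled kernels $\mathcal G_k(x,y)=r_k^{n-1}\mathcal G(y_k+r_kx,y_k+r_ky)$ have two properties. First, $\mathcal G_k(x,y)/\Gamma(x-y)\to1$ locally uniformly. Second, they are holomorphic in $|y|<c|x|$, with bound $C|x|^{1-n}$.

Pass to a weak limit $p_k\rightharpoonup p_\infty$. Fix an integer $j>M+2$ and a radius $R_*\ge1$ with $p_\infty(\partial B'_{R_*})=0$. Subtract the Taylor polynomial of degree $j-1$ at $y=0$ from the rescaled first term, and from $\mathcal G_k(x,\cdot)$ when $|x|>R_*$. The first remainder is locally $O(r_k^{j-1-M})$. For bounded $y$, the remainder from $|x|>R$ is $O(R^{1+M-j})$, uniformly in $k$.

Thus $g_k$, minus a polynomial of degree less than $j$, converges in $L^1_{\rm loc}$. These polynomials are bounded because $g_k$ is bounded in $L^1(B_1')$. So along a subsequence $g_k$ converges to the trace of
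$$z=P+\int\widehat\Gamma(x,\cdot)\,dp_\infty(x).$$
Here $P$ is a harmonic polynomial, even in $x_d$, and $\widehat\Gamma$ is $\Gamma(\cdot-x)$ with the same Taylor subtraction made in $\mathbb R^d$. The function $z$ is even, has polynomial growth in the mean, and satisfies $-\Delta z=2p_\infty$.

We have $z\ge0$ almost everywhere on $\mathbb R^n$. This holds everywhere on $\mathbb R^n$, because each finite value of $z$ is the limit of its averages over balls of $\mathbb R^n$.

Locally, $g_k$ is the integral of a positive kernel against $p_k$ plus a uniformly convergent term. Truncating the kernel gives, for continuous compactly supported $\zeta\ge0$,
$$\int\zeta z\,dp_\infty\le\liminf\int\zeta g_kp_k=0.$$
So $z=0$ holds $p_\infty$-almost everywhere, and $p_\infty$ has locally finite energy. Therefore $z\in H^1_{\rm loc}$ solves the Signorini variational inequality. ∎

**Proposition 4.2.** *Suppose that $e(0,r)$ is not $O(r^\infty)$. Then every sequence $r_k\to0$ has a subsequence with a nonzero Signorini solution $z$ such that all limits of points of $S/r_k$ lie in $S(z)$. If the system is planar, with one dummy variable, then $z$ is planar and homogeneous.*

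*Proof. Step 1: doubling.* There are arbitrarily large gaps, so there is a gap $\beta$ with $\limsup_{r\to0}r^{-\beta}e(0,r)=\infty$. For any such $\beta$ we claim
$$e(0,tr)\le Ct^\beta e(0,r)\qquad(1\le t\le1/r).\tag{4.2}$$
Call $r$ a *record* if it maximizes $s^{-\beta}e(0,s)$ on $[r,1]$. Records accumulate at $0$.

Suppose there are records $r_k\to0$ with no record in $[r_k/k,r_k/2]$. Then $e(0,tr_k)\le Ct^\beta e(0,r_k)$ for $1/k\le t\le1/r_k$. Lemma 4.1, with $e_k=e(0,r_k)$, gives a solution with $e_z(0,1)=1$ that contradicts (4.1). So for some fixed $k$, every sufficiently small $r$ has a record in $[r/k,r]$. This proves (4.2).

Given any sequence $r_k\to0$, we may now apply Lemma 4.1 with $e_k=e(0,r_k)$. We obtain a solution $z$ with $e_z(0,1)=1$.

*Step 2: persistence.* Let $y_k\in S$ with $y_k/r_k\to y$. Let $\beta'$ be a gap such that $e(y_k,s)=o(s^{\beta'})$ as $s\to0$, for each $k$. We claim that
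$$e_z(y,t)\le Ct^{\beta'}\qquad(0<t\le1).\tag{4.3}$$
Otherwise the maximum of $(s/r_k)^{-\beta'}e(y_k,s)/e_k$ over $0<s\le r_k$ tends to infinity. It is attained at some $s_k=o(r_k)$. This maximality and (4.2) verify the hypotheses of Lemma 4.1 at $(y_k,s_k)$, with normalization $e(y_k,s_k)$ and $M=\max(\beta,\beta')$. The limit $z'$ satisfies $e_{z'}(0,1)=1$ and $e_{z'}(0,t)\le t^{\beta'}$ for all $t$. This contradicts (4.1).

At every point of $S$ we have $e=O(s^{2\alpha})$. Taking $\beta'=\alpha$ in (4.3) shows that $y\in S(z)$.

*Step 3: the planar case.* All the limits above have planar Cauchy data, so they are planar. Hence every $\beta\notin\frac12\mathbb N$ can serve as a gap. Let $\beta_*=\sup\{\beta:e(0,r)=O(r^\beta)\}$. Use (4.2) with $\beta\downarrow\beta_*$, and (4.3) with $y_k=0$ and $\beta'\uparrow\beta_*$. The frequency of $z$ is then identically $1+\beta_*$. ∎

### 4.2. Proof of Theorem A

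Take a point of $S$ as the origin, with $e_d$ the inner normal to $\Omega_1$. For $i=2$, reflect $x_d$ to $-x_d$. Put $k_i=\sqrt{Q_i(0)}$ and define the hodograph transform by
$$u_i\big(y',\,y_d+w_i(y)\big)=k_iy_d .$$
Then $w_i\in C^{1,2\alpha}$ and $Jw_i(0)=0$. On $\mathbb R^n$, the function $g=w_1+w_2\ge0$ is the vertical gap between the two boundaries. By (1.2), $p_1$ and $p_2$ define the same function $p\ge0$ of $y'$, and $gp=0$.

Let $F_i(x,u)=\int_0^uf_i(x,s)\,ds$ and $X=(y',y_d+w_i)$. The energy $\int|\nabla u_i|^2+Q_i-2F_i$ transforms into the integral of
$$\mathcal L_i=k_i^2\,\frac{1+|\nabla'w_i|^2}{1+\partial_dw_i}+\big(Q_i(X)-2F_i(X,k_iy_d)\big)(1+\partial_dw_i).$$
The function $w_i$ solves the Euler–Lagrange equation of $\mathcal L_i$ in the interior. Direct differentiation gives
$$\partial_{\xi'}\mathcal L_i=2k_i^2\xi'+O(|y|+|\xi_0|+|\xi'|^2),\qquad\partial_{\xi_d}\mathcal L_i=-p\ \text{ on }\mathbb R^n.$$
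Divide by $2k_i^2$ and multiply $p$ by a suitable constant. We obtain a membrane system.

By Hölder continuity and Theorem 3.2, $e(0,r)$ cannot be $O(r^\infty)$ at a point of $\mathcal B$. So Proposition 4.2 applies at every point of $\mathcal B$.

Suppose $\mathcal H^s(\mathcal B)>0$ for some $s>d-2$. Choose a point where $\mathcal B$ has positive upper density for the Hausdorff content $\mathcal H^s_\infty$. In the coordinates above, there are $r_k\to0$ with
$$\mathcal H^s_\infty\big(\overline{B_1'}\cap S/r_k\big)\ge c>0 .$$
Along a subsequence, these sets eventually lie in any given neighborhood of $S(z)\cap\overline{B_1'}$. That set is $\mathcal H^s$-null, a contradiction.

If $d=2$, a nonzero homogeneous planar solution has $S(z)\subset\{0\}$, by uniqueness for the Cauchy problem. If nonzero points $y_k\in S$ converged to $0\in\mathcal B$, the choice $r_k=|y_k|$ would contradict Proposition 4.2. So the closed set $\mathcal B$ is discrete.

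Finally, near a boundary point outside $\mathcal B$, either $p_i=0$ identically or the two boundaries coincide. These are the analytic one-phase and transmission problems, whose $C^{1,\alpha}$ free boundaries are analytic [KN, KNS]. ∎

### 4.3. Proof of Theorem B

By [DSV1, Corollary 1.3], and by [STV] in the plane, $\partial\Omega_i$ is locally $C^{1,2\alpha}$, for some $\alpha$, outside a closed set of dimension at most $d-5$. That set is empty for $d\le4$, and it meets neither $\partial D$ nor the boundary of another cell. By regularity, at most two of the sets $\Omega_1,\dots,\Omega_k,\mathbb R^d\setminus\overline D$ have a given boundary point in common.

The normalized eigenfunctions $u_i$ are $C^{1,2\alpha}$ up to the regular boundary. Put $p_i=|\nabla u_i|^2-Q_i$. By Hadamard's formula, the first variation of the $i$-th term of (1.1) along a vector field $V$ is $-\int_{\partial\Omega_i}p_i\,V\cdot\nu_i$.

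Inward variations give $p_i\ge0$. Arbitrary variations away from contact give $p_i=0$ there. Moving two touching cells together gives $p_i=p_j$ almost everywhere as functions of the graph variable, and hence everywhere. Thus (1.2) holds near contacts between cells, with $f_i=\lambda_1(\Omega_i)u_i$, and Theorem A applies.

Near a contact point with $\partial D=\{x_d=b(x')\}$ at which $p_i=0$, use the single membrane $w_i-b$. The proof of Theorem A applies unchanged. Where $p_i>0$, the boundary locally equals $\partial D$.

Let $\mathcal B_i$ be the union of all these exceptional sets. Off $\mathcal B_i$, the type of contact is locally constant. In the plane, $\mathcal B_i$ is compact and discrete, hence finite. ∎

## 5. Proof of Theorem C

Say that $x_0\in\Sigma$ has *infinite order* if $|\{u=0\}\cap B_r(x_0)|=O(r^\infty)$ and $u(x)=O(|x-x_0|^\infty)$ on some smooth hypersurface through $x_0$.

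**Proposition 5.1.** *Every point of infinite order belongs to $\Sigma^{\rm an}$.*

*Proof. Step 1: normalization.* Take $x_0=0$ and $f(0)=1$. The blow-up at a singular point is a quadratic polynomial [Ca]. Here it vanishes on a hyperplane, so we may assume $u=x_d^2/2+o(|x|^2)$.

Replace $u$ by $u(r\,\cdot)/r^2$, with $r$ small. Then $Z=\{u=0\}\cap B_6$ lies in $\{|x_d|\le\delta|x'|\}$. Write
$$u=U+\Gamma*\Pi,\qquad\Pi=\tfrac12f\,1_Z\,dX,\qquad\Delta U=f .$$
For small $r$, the function $U-x_d^2/2$ is holomorphic and bounded by $\delta$ on $\mathbb L_5$. Indeed, it is the sum of a small holomorphic solution of $\Delta v=f-1$ and a small harmonic function on $B_6$.

Let $\nu$ be the projection of $\Pi$ to $\mathbb R^n$. Then $\nu(B_t')=O(t^\infty)$. We may assume $H(N_0,1)$ and $\nu(\mathbb R^n)\le e^{-\sqrt{N_0}}$.

Assume $H(N_j,R_j)$ for $j\le k$, dilate $B_{R_k}$ to $B_1$, and put $N=N_k$. Splitting into the annuli with radii $R_j/R_k$ gives
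$$\int\frac{d\nu}{((|x|-1)_++N^{-1/4})^d}+N^{d/4}\int_{B_1'}\frac{d\nu}{|x|^d}\le C\sum_{j\le k}N_j^{d/4}e^{-\sqrt{N_j}}.\tag{5.1}$$
The right side tends to zero as $N_0\to\infty$, uniformly in $k$. Regard $\chi_\ell$ as independent of $x_d$, and define
$$u_\ell=u-\Gamma*(\chi_\ell\Pi),\qquad g_\ell(y)=\min_{|s|\le1}u_\ell(y,s),\qquad g(y)=\min_{|s|\le1}u(y,s).$$
Then $g\ge0$ and $g=O(|y|^\infty)$. Since $\Pi$ has bounded density,
$$\|u-u_\ell\|_{C^1(\mathbb R^d)}\le C\,\nu(B'_{e^{-\ell}})^{1/d}.\tag{5.2}$$
This gives (D2). Let $h_\ell(y)$ be the smallest minimizer in the definition of $g_\ell(y)$. It is interior, because $u_\ell$ is uniformly close to $x_d^2/2$.

*Step 2: analyticity.* Let $\ell\ge\ell_0/3$. The function $u_\ell-U$ is harmonic on $B'_{T_\ell}\times\mathbb R$. Its $C^2$ norm there is at most
$$C\int(1-\chi_\ell)(|x|-T_\ell)^{-d}\,d\nu\le\delta,$$
by (5.1). Fix $c\in B'_{T_\ell}$ and put $r=T_\ell-|c|$. On $(c,h_\ell(c))+\mathbb L_{(1-\eta/2)r}$, the function $u_\ell$ is holomorphic and within $C_\eta\delta$ of $x_d^2/2$ in $C^2$.

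Apply the contraction principle to $s\mapsto s-\partial_du_\ell(y,s)$ on the disc $|s-h_\ell(c)|\le\eta r/4$. It extends $h_\ell$ holomorphically to $c+\mathbb L_{(1-\eta)r}$, with $|\nabla h_\ell|\le C_\eta\delta$. Since $g_\ell=u_\ell(\cdot,h_\ell)$, (D1) follows.

Now let $\ell\ge\ell_0$ and $h=h_{\ell/3}$. By (5.2), the gradients of $u_\ell-u_{\ell/3}$ and $u-u_{\ell/3}$ are at most $m_\ell$. Over $B'_{T_{\ell/3}}$ we have $\partial_{dd}u_{\ell/3}\ge\frac12$, and $\nabla u=0$ on $Z$. Thus, over this ball,
$$|h_\ell-h|\le2m_\ell,\qquad|X_d-h(x)|\le2m_\ell\quad\text{for }(x,X_d)\in Z.\tag{5.3}$$
The function $\partial_d(u_\ell-u_{\ell/3})$ is harmonic over $B'_{T_\ell}$, so its extension to the Lie balls above is bounded by $C_\eta m_\ell$. Comparing the fixed points gives $|h_\ell-h|\le C_\eta m_\ell$ on each $c+\mathbb L_{(1-\eta)r}$ as well.

*Step 3: the sign.* The function $g_\ell(y)$ is locally Lipschitz in $\ell$, uniformly in $y$. Wherever it is differentiable in $\ell$, minimality gives
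$$\partial_\ell g_\ell(y)=\int\widetilde G_X(y)\,|\partial_\ell\chi_\ell(x)|\,d\Pi(X),\qquad\widetilde G_X(y)=\Gamma\big(y-x,\ h_\ell(y)-X_d\big),$$
where $X=(x,X_d)$. The same formula holds for the holomorphic extensions near $0$.

Fix $X\in Z$ with $t=|x|$ as in (2.6). Define $G(y)=\Gamma(y-x,\,h(y)-h(x))$ on $B'_{\sqrt t}$, and $G=\Gamma(\cdot-x)$ elsewhere. On $B'_{\sqrt t}$,
$$G(x+z)=\Gamma(z)\Big(1+\frac{(h(x+z)-h(x))^2}{z\cdot z}\Big)^{(2-d)/2}.$$
On all the complex sets in (K2)–(K4), we have $|z\cdot z|\ge c_\eta|z|^2$ and $|h(x+z)-h(x)|\le C_\eta\delta|z|$. So $G$ is admissible for small $\delta$, and $\mathcal M[G]\le-c_*\mu(t)/\lambda$.

We compare $\widetilde G_X$ with $G$ in three regions.

* At real points of $B'_{\sqrt t}$, (5.3) gives
$$|\widetilde G_X-G|\le C\min(|z|^{1-n},m_\ell|z|^{-n})\le Cm_\ell^{1/2}|z|^{1/2-n}.$$
The last function is integrable in $z\in B_2'$.
* At $s\omega$ with $s\in T_\ell\mathcal D_\eta$, we have $|z|\ge c_\eta(t-T_\ell)\gg m_\ell$. The difference is holomorphic there, and at most $C_\eta m_\ell(t-T_\ell)^{-n}$.
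* Outside $B'_{\sqrt t}$, both kernels are tame, and $\mu\le\mu(t)^{1/2}$ by (2.1).

Using (2.7) for the first two regions, we get $\mathcal M[\widetilde G_X-G]=o(\mu(t)/\lambda)$. This proves (D3).

The iteration gives $\nu(B'_{1/2})=0$. So $\Delta u=f$ near $0$, and $u$ is analytic there. The set $\{\partial_du=0\}$ is an analytic graph near $0$. On it, $u$ equals the analytic function $g$, which vanishes to infinite order and hence identically. This graph is $\{u=0\}$ near $0$. ∎

*Proof of Theorem C.* By [FZ, Theorem 1.1], there is a closed set $\Sigma^\infty\subset\Sigma$ with $\dim_{\mathcal H}(\Sigma\setminus\Sigma^\infty)\le d-2$, on which $u$ has polynomial expansions of all orders that are smooth in the sense of Whitney. Whitney's extension theorem gives a smooth $\tilde u$ such that $u-\tilde u$ vanishes to infinite order at each point of $\Sigma^\infty$. The singular points whose quadratic blow-up has rank at least two form a set of dimension at most $d-2$ [Ca].

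Near a point of $\Sigma^\infty$ of rank one, choose coordinates with $\partial_{dd}\tilde u>0$. Then $\{\partial_d\tilde u=0\}$ is a smooth graph $x_d=\tilde h(y)$ that locally contains $\Sigma^\infty$. The function $\tilde g(y)=\tilde u(y,\tilde h(y))$ vanishes on the projection of $\Sigma^\infty$. Its zeros of finite order lie in countably many hypersurfaces of $\mathbb R^{d-1}$.

Since $\tilde u-\tilde g\asymp(x_d-\tilde h)^2$, every point of $\Sigma^\infty$ at which $\tilde g$ vanishes to infinite order has infinite order in our sense. Proposition 5.1 now gives $\dim_{\mathcal H}(\Sigma\setminus\Sigma^{\rm an})\le d-2$. This set is closed, and the regular part of the free boundary is analytic [Ca, KN].

Next, $\Sigma^\infty\cap\Sigma^{\rm an}$ is dense in the hypersurface $\Sigma^{\rm an}$, for dimensional reasons. So any limit point of $\Sigma^{\rm an}$ in $D$ lies in $\Sigma^\infty$, and has rank one by continuity. Near it, $\tilde g$ vanishes on the projection of $\Sigma^{\rm an}$, which is open. Hence $\tilde g$ vanishes to infinite order at the limit point. By Proposition 5.1, $\Sigma^{\rm an}$ is closed.

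Finally, suppose that $D$ is convex and $\{u=0\}$ is compact. A component of $\Sigma^{\rm an}$ would be a compact hypersurface enclosing a region of $D$. The nonnegative subharmonic function $u$ would vanish in that region, contrary to the definition of $\Sigma^{\rm an}$. So $\Sigma^{\rm an}=\emptyset$. ∎
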